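\documentclass[10pt,oneside,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\bra}[1]{\langle #1 \rangle}
\newcommand{\one}[1]{\mathbf{1}_{#1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}

\title[Multipliers without heat kernel bounds]
{$L^{p}$ estimates for functions of selfadjoint operators without heat kernel bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a nonnegative selfadjoint operator whose resolvent is dominated, up to a constant, by the resolvent of a symmetric Markov semigroup. We prove that uniform $L^{q}$ bounds for the dyadic pieces of $g(H)$ imply a H\"ormander type multiplier theorem on $L^{p}$, $q<p<q'$, with no loss of smoothness. The underlying space is an arbitrary $\sigma$-finite measure space: no metric, doubling condition or heat kernel estimate is used. We also prove that on every $L^{p}$, $1<p<\infty$, the angle of the $H^{\infty}$ calculus of $H$ equals its angle of sectoriality. The results apply to all symmetric contraction semigroups, in particular to electromagnetic Schr\"odinger operators on arbitrary open sets. The proofs rest on a Calder\'on--Zygmund decomposition built from the resolvent alone.
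\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

If $H$ is a nonnegative selfadjoint operator on an $L^{2}$ space, the spectral theorem defines $g(H)$ for every bounded $g$, but says nothing about its action on $L^{p}$ for $p\ne2$. Since the work of Hebisch \cite{Heb}, the usual way to obtain such information has been to assume a pointwise bound on the heat kernel. To state a typical result, fix a smooth function $\phi\ge0$ supported in $[1/2,2]$ with $\sum_{j\in\mathbb{Z}}\phi(2^{j}\lambda)=1$ for $\lambda>0$, and set
\begin{equation*}
  S_{t}g(\lambda)=g(t\lambda),\qquad
  \mu_{a}(g)=\sup_{t>0}\|\bra{\xi}^{a}\mathcal{F}[\phi S_{t}g]\|_{L^{1}},
  \qquad \bra{\xi}=(1+\xi^{2})^{1/2}.
\end{equation*}
We quote the version of Cacciafesta and D'Ancona; see also \cite{DOS}.

\begin{theorem}[\cite{CD}]\label{the:known}
  Suppose that $H\ge0$ is selfadjoint on $L^{2}(\mathbb{R}^{n})$ and that
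  \begin{equation}\label{eq:gauss}
    |e^{-tH}(x,y)|\le K_{0}t^{-n/2}e^{-|x-y|^{2}/(dt)},\qquad t>0.
  \end{equation}
  If $\mu_{a}(g)<\infty$ for some $a>n/2$, then $g(\sqrt H)$ is of weak type $(1,1)$ and is bounded on $L^{p}$ for $1<p<\infty$.
\end{theorem}

Proofs of such theorems have two steps. The first is a \emph{single scale estimate}, that is, a bound for $g(tH)$ which is uniform in $t$, for $g$ supported in $[1/2,2]$. This step is clearly necessary, and it is where the dimension and the particular operator enter. The second step sums over the scales by Calder\'on--Zygmund theory. It uses balls, the doubling property and the decay of kernels away from the diagonal.

For Fourier multipliers, Carbery \cite{Car} and Seeger \cite{See} showed that the second step costs no smoothness. Sikora, Yan and Yao \cite{SYY} extended this principle to operators satisfying Davies--Gaffney and generalized gaussian estimates on doubling spaces; see also \cite{COSY}. Without doubling, one has had to construct a Calder\'on--Zygmund theory suited to the space at hand, as Hebisch and Steger \cite{HS} did for certain groups of exponential growth. In the abstract theory of Kriegler and Weis \cite{KW}, multiplier theorems are characterized by $R$-bounds. These are square function estimates, and thus still involve all scales at once.

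Our purpose is to show that the second step requires no geometry at all. Let $(X,dx)$ be a $\sigma$-finite measure space. A \emph{Markov generator} is a selfadjoint operator $L\ge0$ on $L^{2}(X)$ such that $0\le f\le1$ implies $0\le e^{-tL}f\le1$. In place of \eqref{eq:gauss} we use the following condition.

\smallskip
\textsc{Assumption (D)}. $H\ge0$ is selfadjoint on $L^{2}(X)$, and there are a Markov generator $L$ and a constant $K\ge1$ such that
\begin{equation}\label{eq:D}
  |(1+tH)^{-1}f|\le K(1+tL)^{-1}|f|,\qquad t>0,\ f\in L^{2}(X).
\end{equation}

\begin{remark}\label{rem:examples}
  Condition (D) follows from $|e^{-tH}f|\le Ke^{-tL}|f|$ by integration in $t$. In particular it holds in the following cases.

  (a) $H$ is any Markov generator: the Laplacian of an arbitrary Riemannian manifold or graph, the generator of a symmetric jump process or of a symmetric infinite dimensional diffusion.

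  (b) $H$ generates a \emph{symmetric contraction semigroup}, that is, $e^{-tH}$ is a contraction on every $L^{p}$, with no positivity assumed. One takes for $e^{-tL}$ the modulus semigroup \cite{Kip,Kub}. It is the supremum of the products $|e^{-t_{1}H}|\cdots|e^{-t_{k}H}|$ with $t_{1}+\dots+t_{k}=t$, and hence is symmetric.

  (c) $H$ satisfies \eqref{eq:gauss}. Then $L$ is a multiple of $-\Delta$.
\end{remark}

We write $\|T\|_{p\to p}$ for the best constant in $\|Tf\|_{p}\le C\|f\|_{p}$, $f\in L^{2}\cap L^{p}$. Multipliers are functions on $(0,\infty)$, extended by $g(0)=0$.

Smoothness may be measured in almost any way. Let $\B$ be a normed space of functions on $\mathbb{R}$ supported in $[1/2,2]$. We call $\B$ \emph{admissible} if complex conjugation is an isometry of $\B$ and, for some $0<\delta<1$ and some integer $N\ge1$, there are continuous inclusions
\begin{equation*}
  \{g\in C^{N}(\mathbb{R}):\operatorname{supp}g\subseteq[1/2,2]\}\subseteq\B\subseteq C^{\delta}(\mathbb{R}).
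\end{equation*}
The H\"older norms are admissible, and so are the Sobolev norms $H^{s}_{r}$ with $s>1/r$ and the norms $\|\bra{\xi}^{a}\widehat g\|_{L^{1}}$ with $a>0$. Our main result is the following.

\begin{theorem}\label{the:main}
  Let $H$ satisfy (D), let $\B$ be admissible and let $1\le q<2$. Assume that
  \begin{equation}\label{eq:single}
    \|g(tH)\|_{q\to q}\le M\|g\|_{\B}\qquad\text{for all $t>0$ and $g\in\B$.}
  \end{equation}
  Then, for every $q<p<q'$ and every function $g$ on $(0,\infty)$,
  \begin{equation}\label{eq:multi}
    \|g(H)\|_{p\to p}\le C\sup_{t>0}\|\phi S_{t}g\|_{\B}.
  \end{equation}
  The constant depends only on $p,q,K,M$ and $\B$.
\end{theorem}

The theorem comes from an inequality for individual multipliers. We say that $H$ satisfies $(\mathrm{S}_{q})$ if \eqref{eq:single} holds for the $C^{N}$ norm, with some $N\ge1$ and some $M$.

\begin{theorem}\label{the:log}
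  Let $H$ satisfy (D) and $(\mathrm{S}_{q})$, let $1\le q<p\le2$ and $0<\delta<1$. Assume that, for all $t>0$,
  \begin{equation*}
    \|g\|_{L^{\infty}}\le A,\qquad
    \|\phi(tH)g(H)\|_{q\to q}\le A,\qquad
    \|\phi S_{t}g\|_{C^{\delta}}\le B.
  \end{equation*}
  Then
  \begin{equation}\label{eq:log}
    \|g(H)\|_{p\to p}\le C(p,q,\delta,K,M,N)\,A\,
    \bigl[\log(2+B/A)\bigr]^{\frac1p-\frac12}.
  \end{equation}
\end{theorem}

\begin{remark}\label{rem:sharp}
  The power of the logarithm is the one in Seeger's Euclidean inequality \cite{See}, and it cannot be lowered. Assumption (D) cannot be omitted: there is a Fourier multiplier operator on $\mathbb{R}$ which satisfies $(\mathrm{S}_{1})$ but has no multiplier theorem of finite order on any $L^{p}$, $p\ne2$. Both facts are verified in the Appendix.
\end{remark}

The optimal smoothness in a multiplier theorem can therefore be read off from norm estimates at one scale.

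\begin{corollary}\label{cor:order}
  Let $H$ satisfy (D), and let $1\le q<p<q'$.

  (i) Suppose that for some $a>0$
  \begin{equation}\label{eq:growth}
    \|e^{-zH}\|_{q\to q}\le M(|z|/\Re z)^{a},\qquad\Re z>0.
  \end{equation}
  Then $\|g(H)\|_{p\to p}\le C\mu_{a}(g)$. In particular $\|H^{iy}\|_{p\to p}\le C(1+|y|)^{a}$.

  (ii) Suppose that $(\mathrm{S}_{q})$ holds, and that \eqref{eq:single} holds on $L^{p}$ with the norm of $H^{s}_{r}$, where $1<r<\infty$ and $s>1/r$. Then \eqref{eq:multi} holds on the same $L^{p}$ with the norm of $H^{\sigma}_{r}$, for every $\sigma>s$.
\end{corollary}

\begin{remark}\label{rem:converse}
  For $g(\lambda)=e^{-z\lambda}$ one has $\mu_{a}(g)\le C(|z|/\Re z)^{a}$. Hence the conclusion of (i) implies in turn \eqref{eq:growth} on $L^{p}$. Thus $H$ has a H\"ormander calculus of finite order on each $L^{p}$, $1<p<\infty$, if and only if on each of these spaces $e^{-zH}$ obeys a bound of the form \eqref{eq:growth}. Under (D), the $R$-bounds of \cite{KW} can be replaced by norm bounds.
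\end{remark}

Many operators satisfying (D) have only a holomorphic calculus on $L^{p}$, and then the quantity of interest is an angle. Let $\Sigma_{\nu}=\{z\ne0:|\arg z|<\nu\}$. The \emph{angle of sectoriality} $\omega_{p}$ is the infimum of the $\nu\in(0,\pi)$ such that $z(z-H)^{-1}$ is uniformly bounded on $L^{p}$ for $|\arg z|\ge\nu$. The \emph{angle of the $H^{\infty}$ calculus} $\omega_{p}^{\infty}$ is the infimum of the $\nu$ such that
\begin{equation}\label{eq:hinfty}
  \|g(H)\|_{p\to p}\le C_{\nu}\sup_{\Sigma_{\nu}}|g|
  \qquad\text{for all bounded holomorphic $g$ on $\Sigma_{\nu}$.}
\end{equation}
One always has $\omega_{p}\le\omega_{p}^{\infty}$. The question of equality for sectorial operators goes back to \cite{CDMY}. It has a negative answer in general Banach spaces \cite{Kal}, and even on closed subspaces of $L^{p}$ \cite{KLW}.

For symmetric contraction semigroups, the results of Stein \cite{Ste} and Cowling \cite{Cow} were brought to their optimal universal form by Carbonaro and Dragi\v{c}evi\'c \cite{CaDr}, who proved $\omega_{p}^{\infty}\le\arcsin|1-2/p|$. This does not determine $\omega_{p}^{\infty}$ for an individual operator. On doubling spaces the two angles can be compared by means of heat kernel bounds \cite{DR,DM}. As far as we know, their equality was open for general Markov generators.

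\begin{theorem}\label{the:angle}
  If $H$ satisfies (D), then $H$ has a bounded $H^{\infty}$ calculus on $L^{p}$ for every $1<p<\infty$, and
  \begin{equation*}
    \omega_{p}^{\infty}=\omega_{p}.
  \end{equation*}
  In particular, this holds for every symmetric contraction semigroup.
\end{theorem}

\begin{remark}\label{rem:compare}
  For symmetric contraction semigroups the bound $\omega_{p}\le\arcsin|1-2/p|$ is known from \cite{LP,Kri}. Theorem \ref{the:angle} thus recovers the angle of \cite{CaDr} without Bellman functions, although not the finer information on the boundary of the sector obtained there. In the other direction, we do not obtain the endpoint weak type estimate of Theorem \ref{the:known}, nor the estimates with general $A_{p}$ weights of \cite{CD}. Moreover, \cite{SYY} covers some operators on doubling spaces which do not satisfy (D).
\end{remark}

Our method combines several known ideas with a new way of measuring distances. As in \cite{Heb,DM}, the mean value in the Calder\'on--Zygmund decomposition is replaced by a smoothing operator. The stopping time and the estimate of the good part imitate Gundy's decomposition of martingales \cite{Gun}. As in \cite{Car,See}, a uniform bound in $L^{q}$ is interpolated with decay in $L^{2}$. The new point is the source of this decay. Cutoff functions made from $(1+tL)^{-1}\one{E}$ take the place of Whitney cubes. Their Dirichlet energies are summable over the scales by the spectral theorem, and they control all the commutators that we need.

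Section \ref{sec:resolvent} contains the decomposition and the resolvent estimates. Theorems \ref{the:main} and \ref{the:log} and Corollary \ref{cor:order} are proved in Section \ref{sec:bdd}, and Theorem \ref{the:angle} in Section \ref{sec:holo}. In Section \ref{sec:em} we discuss electromagnetic operators and weighted spaces.

\section{Resolvent estimates and a Calder\'on--Zygmund decomposition}\label{sec:resolvent}

From now on $H$ satisfies (D), $|E|$ denotes the measure of a set $E$, and
\begin{equation*}
  Q_{t}=(1+tH)^{-1},\qquad R_{t}=(1+tL)^{-1},\qquad
  \E(u)=\|L^{1/2}u\|_{2}^{2},\qquad
  \psi(\lambda)=\frac{\lambda}{(1+\lambda)^{2}}.
\end{equation*}
Note that $\psi(tH)=Q_{t}(1-Q_{t})$. The operators $R_{t}$ extend to positive contractions of $L^{r}$ for $1\le r\le\infty$, so that $\|Q_{t}\|_{r\to r}\le K$.

We use two standard properties of Markov generators. First, if $F$ is a Lipschitz function with $F(0)=0$ and $v\in D(L^{1/2})$ is real, then $\E(F(v))\le\operatorname{Lip}(F)^{2}\E(v)$; see \cite{Ouh}. Second, $R_{t}$ is an average of the ergodic means of $e^{-sL}$. The Hopf--Dunford--Schwartz theorem \cite[Section VIII.7]{DS} therefore gives
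\begin{equation}\label{eq:hopf}
  |\{\textstyle\sup_{t}R_{t}f>\alpha\}|\le C\alpha^{-1}\|f\|_{1},\qquad f\ge0,
\end{equation}
with an absolute constant $C$.

We also need two elementary inequalities. The identity $(t-s)R_{t}R_{s}=tR_{t}-sR_{s}$ implies
\begin{equation}\label{eq:harnack}
  R_{t}R_{s}f\le2R_{t}f\qquad\text{if $f\ge0$ and $s\le t/2$.}
\end{equation}
Since $\psi(\lambda)\le\min\{\lambda,1/\lambda\}$, we have
\begin{equation}\label{eq:sumpsi}
  \sum_{j}\psi(t_{j}\lambda)\le4\qquad\text{if $t_{j+1}\ge2t_{j}$ for all $j$.}
\end{equation}

\begin{lemma}\label{lem:CZ}
  Let $t_{1},\dots,t_{J}>0$ satisfy $t_{j+1}\ge2t_{j}$, let $|E|<\infty$ and $0<\alpha\le1$. There exist a set $E^{*}$, a partition $E=A_{0}\cup\dots\cup A_{J}$, numbers $b_{i}\ge|A_{i}|$ and functions $u_{1},\dots,u_{J}\in D(L^{1/2})$ such that
  \begin{gather}
    |E^{*}|\le C\alpha^{-1}|E|,\qquad\sum_{i}b_{i}\le5|E|,\label{eq:CZ1}\\
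    0\le u_{i}\le1,\quad u_{i}=1\text{ on }A_{i},\quad
    u_{i}=0\text{ outside }E^{*},\quad
    t_{i}\E(u_{i})\le4\alpha^{-2}b_{i},\label{eq:CZ2}\\
    \Bigl\|\sum_{i=0}^{J-1}R_{t_{i+1}}\one{A_{i}}\Bigr\|_{2}^{2}\le5\alpha|E|.\label{eq:CZ3}
  \end{gather}
\end{lemma}

\begin{proof}
  Let $v_{i}=R_{t_{i}}\one{E}$ for $1\le i\le J$. We put a point $x\in E$ in $A_{i}$ if $i$ is the largest index with $v_{i}(x)>\alpha$, and in $A_{0}$ if there is no such index. Define
  \begin{equation*}
    E^{*}=\{\max_{i}v_{i}>\alpha/2\},\qquad
    u_{i}=\min\{1,(2v_{i}/\alpha-1)_{+}\},\qquad
    b_{i}=|A_{i}|+t_{i}\E(v_{i})
  \end{equation*}
  for $i\ge1$, and $b_{0}=|A_{0}|$. Then \eqref{eq:CZ2} is clear, and the bound on $|E^{*}|$ is \eqref{eq:hopf}. Since $t_{i}\E(v_{i})=(\psi(t_{i}L)\one{E},\one{E})$, the second inequality in \eqref{eq:CZ1} follows from \eqref{eq:sumpsi}.

  The left hand side of \eqref{eq:CZ3} equals
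  \begin{equation*}
    \sum_{i<J}(R_{t_{i+1}}^{2}\one{A_{i}},\one{A_{i}})
    +2\sum_{i<J}\sum_{k<i}(R_{t_{i+1}}R_{t_{k+1}}\one{A_{k}},\one{A_{i}}).
  \end{equation*}
  In the first sum we use the operator inequality $R_{t}^{2}\le R_{t}$. In the second we use \eqref{eq:harnack} and the disjointness of the sets $A_{k}\subseteq E$. The total is at most $5\sum_{i<J}\int_{A_{i}}v_{i+1}$, and $v_{i+1}\le\alpha$ on $A_{i}$.
\end{proof}

The next lemma splits a function into a good part and a bad part.

\begin{lemma}\label{lem:split}
  In the setting of Lemma \ref{lem:CZ}, let $|f|\le\one{E}$, $f_{i}=f\one{A_{i}}$ and $\psi_{j}=\psi(t_{j}H)$. Then, for $1\le j\le J$,
  \begin{equation}\label{eq:split}
    \psi_{j}f=\psi_{j}G+U_{j}+\sum_{i\ge j}\psi_{j}f_{i},
  \end{equation}
  where
  \begin{equation}\label{eq:good}
    \|G\|_{2}^{2}\le5K^{2}\alpha|E|,\qquad
    \sum_{j}\|U_{j}\|_{r}^{r}\le C(K)|E|\quad\text{for $1\le r\le2$.}
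  \end{equation}
\end{lemma}

\begin{proof}
  Identity \eqref{eq:split} holds with
  \begin{equation*}
    G=\sum_{i<J}Q_{t_{i+1}}f_{i},\qquad
    U_{j}=\sum_{i<j}\psi_{j}(1-Q_{t_{i+1}})f_{i}-\sum_{j\le i<J}\psi_{j}Q_{t_{i+1}}f_{i}.
  \end{equation*}
  The estimate for $G$ follows from \eqref{eq:D} and \eqref{eq:CZ3}. The identities
  \begin{equation*}
    \psi(tH)(1-Q_{s})=\frac st\,(1-Q_{t})^{2}Q_{s},\qquad
    \psi(tH)Q_{s}=\frac ts\,Q_{t}^{2}(1-Q_{s})
  \end{equation*}
  give $\|U_{j}\|_{r}\le C\sum_{i}2^{-|i-j|}|A_{i}|^{1/r}$. We conclude by Young's inequality for sequences.
\end{proof}

It remains to control the last sum in \eqref{eq:split} outside $E^{*}$. The following lemma replaces the off-diagonal decay of kernels. We identify a function $u$ with the operator of multiplication by $u$.

\begin{lemma}\label{lem:comm}
  Let $u\in D(L^{1/2})$, $0\le u\le1$, and $t>0$. Then
  \begin{equation}\label{eq:leak}
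    \int_{\{u=0\}}R_{t}^{k}\one{\{u=1\}}\le2kt\,\E(u),\qquad k\ge1.
  \end{equation}
  Moreover, if $1\le q<2$ and $\kappa=\frac1q-\frac12$, then
  \begin{equation}\label{eq:comm}
    \|[u,Q_{t}]F\|_{2}\le2K\,(t\,\E(u))^{\kappa}\|F\|_{q'},\qquad F\in L^{2}\cap L^{q'}.
  \end{equation}
\end{lemma}

\begin{proof}
  Let $S=R_{t}^{k}$. Since $S$ is positive and $S1\le1$, we have $(Sv)^{2}\le S(v^{2})$ for every bounded real $v$. For a bounded real $v\in L^{2}$ set
  \begin{equation*}
    \Gamma(v)=v^{2}-2vSv+S(v^{2}).
  \end{equation*}
  Then $\Gamma(v)\ge0$, and since $S$ is a contraction of $L^{1}$,
  \begin{equation}\label{eq:gamma}
    \int\Gamma(v)\le2((1-S)v,v).
  \end{equation}
  For $v=u$ the right hand side is at most $2kt\,\E(u)$, because $1-(1+t\lambda)^{-k}\le kt\lambda$. On $\{u=0\}$ we have $\Gamma(u)=S(u^{2})\ge S\one{\{u=1\}}$, and \eqref{eq:leak} follows.

  Now take $k=1$ and $F\in L^{2}\cap L^{\infty}$, and let $v\in L^{2}$ be real and take finitely many values. On the set $\{v=c\}$ we have $[v,Q_{t}]F=Q_{t}((c-v)F)$. On this set, \eqref{eq:D} gives
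  \begin{equation*}
    |[v,Q_{t}]F|^{2}\le K^{2}\|F\|_{\infty}^{2}(R_{t}|c-v|)^{2}
    \le K^{2}\|F\|_{\infty}^{2}R_{t}((c-v)^{2})
    \le K^{2}\|F\|_{\infty}^{2}\Gamma(v).
  \end{equation*}
  We integrate, use \eqref{eq:gamma}, and let $v\to u$ in $L^{2}$. Since $F$ and $Q_{t}F$ are bounded, we obtain
  \begin{equation*}
    \|[u,Q_{t}]F\|_{2}^{2}\le2K^{2}\|F\|_{\infty}^{2}\,t\,\E(u).
  \end{equation*}
  This is \eqref{eq:comm} for $q=1$. The general case follows by interpolation with the trivial bound $\|[u,Q_{t}]\|_{2\to2}\le2$.
\end{proof}

\begin{remark}\label{rem:interp}
  We shall use the following criterion twice. Let $\mathcal{T}$ be a sublinear operator which is bounded on $L^{2}$, let $1\le r<2$, and suppose that
  \begin{equation}\label{eq:restricted}
    |\{|\mathcal{T}f|>\alpha\}|\le C\alpha^{-r}\log^{2}(2/\alpha)\,|E|
    \qquad\text{for $|f|\le\one{E}$, $0<\alpha\le1$.}
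  \end{equation}
  For $\alpha>1$ the $L^{2}$ bound gives the estimate $C\alpha^{-2}|E|$. Hence $\mathcal{T}$ is of restricted weak type $(p_{1},p_{1})$ for all $r<p_{1}\le2$. By the Stein--Weiss form of the Marcinkiewicz theorem \cite[Theorem 1.4.19]{Gra}, $\mathcal{T}$ is bounded on $L^{p}$ for $r<p\le2$. Its norm depends only on $p$, $r$ and the two given constants.
\end{remark}

As a first application we obtain Littlewood--Paley inequalities for $H$. All sums in the next statement are finite.

\begin{lemma}\label{lem:LP}
  Let $\tau>0$, $\psi_{j}=\psi(2^{j}\tau H)$ and $1<p<\infty$. Then, with $C=C(K,p)$,
  \begin{equation}\label{eq:LP}
    \Bigl\|\Bigl(\sum_{j}|\psi_{j}f|^{2}\Bigr)^{1/2}\Bigr\|_{p}\le C\|f\|_{p},\qquad
    \Bigl\|\sum_{j}\psi_{j}F_{j}\Bigr\|_{p}\le
    C\Bigl\|\Bigl(\sum_{j}|F_{j}|^{2}\Bigr)^{1/2}\Bigr\|_{p}.
  \end{equation}
\end{lemma}

\begin{proof}
  Changing $\tau$, we may assume that $1\le j\le J$. Let $T=\sum_{j}\epsilon_{j}\psi_{j}$ with $\epsilon_{j}=\pm1$. By \eqref{eq:sumpsi} we have $\|T\|_{2\to2}\le4$.

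  Given $|f|\le\one{E}$ and $0<\alpha\le1$, apply Lemmas \ref{lem:CZ} and \ref{lem:split} with $t_{j}=2^{j}\tau$, and put $Z=X\setminus E^{*}$. We have $|\psi_{j}f_{i}|\le K^{2}(R_{t_{j}}+R_{t_{j}}^{2})\one{A_{i}}$. For $i\ge j$, \eqref{eq:leak} and \eqref{eq:CZ2} therefore give
  \begin{equation*}
    \|\one{Z}\psi_{j}f_{i}\|_{1}\le C\min\{1,\alpha^{-2}2^{j-i}\}\,b_{i}.
  \end{equation*}
  Summing over $j\le i$ and over $i$, and using \eqref{eq:good} with $r=1$, we find
  \begin{equation*}
    \|\one{Z}(Tf-TG)\|_{1}\le C\log(2/\alpha)|E|.
  \end{equation*}
  It follows that
  \begin{equation*}
    |\{|Tf|>\alpha\}|\le|E^{*}|+C\alpha^{-2}\|G\|_{2}^{2}+C\alpha^{-1}\log(2/\alpha)|E|
    \le C\alpha^{-1}\log(2/\alpha)|E|.
  \end{equation*}
  By Remark \ref{rem:interp}, $T$ is bounded on $L^{p}$ for $1<p\le2$. Being selfadjoint, it is bounded for all $1<p<\infty$, uniformly in $J$, $\tau$ and the signs. Khintchine's inequality gives the first estimate in \eqref{eq:LP}, and the second is its dual.
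\end{proof}

\section{Bounded functions of the operator: Theorems \ref{the:main} and \ref{the:log}}\label{sec:bdd}

\subsection{Summation over the scales}
Let $t,\Lambda,c>0$. We say that a bounded operator $T$ on $L^{2}$ is \emph{$(\Lambda,c)$-local at scale $t$} if
\begin{equation}\label{eq:local}
  \|\one{\{u=0\}}Tf\|_{2}\le\Lambda\,\theta^{c}\,b^{1/2}
\end{equation}
whenever $u\in D(L^{1/2})$, $0\le u\le1$, $0<\theta\le1$, and
\begin{equation}\label{eq:test}
  |f|\le\one{A},\qquad A\subseteq\{u=1\},\qquad|A|\le b,\qquad t\,\E(u)\le\theta b.
\end{equation}
Under these conditions $uf=f$, so that
\begin{equation}\label{eq:tocomm}
  \one{\{u=0\}}Tf=-\one{\{u=0\}}[u,T]f.
\end{equation}

All our theorems will follow from the next estimate.

\begin{proposition}\label{pro:sum}
  Let $1\le q<p\le2$, $\Lambda\ge2$, $c>0$ and $\tau>0$. Set $t_{j}=2^{j}\tau$ and $\psi_{j}=\psi(t_{j}H)$. For $j$ in a finite interval of integers, let $T_{j}$ be operators such that
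  \begin{equation*}
    \|T_{j}\|_{2\to2}\le1,\qquad\|T_{j}\|_{q\to q}\le1,\qquad
    T_{j}\psi_{j}\text{ is $(\Lambda,c)$-local at scale $t_{j}$.}
  \end{equation*}
  Then
  \begin{equation}\label{eq:sum}
    \Bigl\|\sum_{j}\psi_{j}T_{j}\psi_{j}^{2}\Bigr\|_{p\to p}\le
    C(K,p,q,c)\,(\log\Lambda)^{\frac1p-\frac12}.
  \end{equation}
\end{proposition}

\begin{proof}
  Let $m$ be the smallest integer such that $\rho=2^{m}\ge\Lambda$. For a residue class $\nu$ modulo $m$ define
  \begin{equation*}
    \mathcal{G}_{\nu}f=\Bigl(\sum_{j\equiv\nu}|T_{j}\psi_{j}f|^{2}\Bigr)^{1/2}.
  \end{equation*}
  We first prove that
  \begin{equation}\label{eq:lacunary}
    \|\mathcal{G}_{\nu}f\|_{p}\le C(K,p,q,c)\|f\|_{p}.
  \end{equation}
  For this step we relabel the indices in the class as $1,\dots,J$, so that $t_{j+1}=\rho t_{j}$. By \eqref{eq:sumpsi}, $\mathcal{G}_{\nu}$ is bounded on $L^{2}$. Let $r=(p+q)/2$ and define $\eta\in(0,1)$ by $\frac1r=\frac{1-\eta}{q}+\frac\eta2$. Note that $\|T_{j}\|_{r\to r}\le1$. By Remark \ref{rem:interp}, it suffices to verify \eqref{eq:restricted} for $\mathcal{G}_{\nu}$.

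  Let $|f|\le\one{E}$ and $0<\alpha\le1$. Apply Lemmas \ref{lem:CZ} and \ref{lem:split}, and put $Z=X\setminus E^{*}$. For $l=i-j\ge0$ we always have
  \begin{equation}\label{eq:trivial}
    \|T_{j}\psi_{j}f_{i}\|_{q}\le Cb_{i}^{1/q},\qquad
    \|T_{j}\psi_{j}f_{i}\|_{r}\le Cb_{i}^{1/r}.
  \end{equation}
  Suppose now that
  \begin{equation*}
    l\ge l_{0}=4\log_{2}(2/\alpha)+4/c.
  \end{equation*}
  By \eqref{eq:CZ2}, the conditions \eqref{eq:test} hold for $f_{i},A_{i},u_{i},b_{i}$ at scale $t_{j}$, with
  $\theta=4\alpha^{-2}\rho^{-l}\le\rho^{-l/2}$. Since $Z\subseteq\{u_{i}=0\}$, locality gives
  \begin{equation*}
    \|\one{Z}T_{j}\psi_{j}f_{i}\|_{2}\le\rho^{1-cl/2}b_{i}^{1/2}\le2^{-cl/4}b_{i}^{1/2}.
  \end{equation*}
  By H\"older's inequality and the first bound in \eqref{eq:trivial},
  \begin{equation}\label{eq:decay}
    \|\one{Z}T_{j}\psi_{j}f_{i}\|_{r}\le C2^{-c\eta l/4}b_{i}^{1/r},\qquad l\ge l_{0}.
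  \end{equation}
  Let $W_{j}=T_{j}U_{j}+\sum_{i\ge j}T_{j}\psi_{j}f_{i}$. We use \eqref{eq:trivial} for $l<l_{0}$, \eqref{eq:decay} for $l\ge l_{0}$, and \eqref{eq:good} for the terms $T_{j}U_{j}$. By Young's inequality and \eqref{eq:CZ1},
  \begin{equation*}
    \Bigl(\sum_{j}\|\one{Z}W_{j}\|_{r}^{r}\Bigr)^{1/r}\le
    C\,l_{0}\,|E|^{1/r}\le C\log(2/\alpha)|E|^{1/r}.
  \end{equation*}
  Since $r\le2$, \eqref{eq:split} implies the pointwise inequality
  $\mathcal{G}_{\nu}f\le\mathcal{G}_{\nu}G+(\sum_{j}|W_{j}|^{r})^{1/r}$. Consequently
  \begin{equation*}
    |\{\mathcal{G}_{\nu}f>\alpha\}|\le
    |E^{*}|+C\alpha^{-2}\|G\|_{2}^{2}+C\alpha^{-r}\log^{r}(2/\alpha)|E|.
  \end{equation*}
  The first two terms are at most $C\alpha^{-1}|E|$. This proves \eqref{eq:restricted}, and hence \eqref{eq:lacunary}.

  We return to the original indices and combine the $m$ classes. Let $\epsilon_{k}$ be independent random signs, and set
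  \begin{equation*}
    f^{\epsilon}_{\nu}=\sum_{k\equiv\nu}\epsilon_{k}\psi_{k}f,\qquad
    \mathcal{S}_{\nu}f=\Bigl(\sum_{k\equiv\nu}|\psi_{k}f|^{2}\Bigr)^{1/2}.
  \end{equation*}
  For $j\equiv\nu$ we have $T_{j}\psi_{j}^{2}f=\mathbb{E}[\epsilon_{j}T_{j}\psi_{j}f_{\nu}^{\epsilon}]$. By Minkowski's inequality and \eqref{eq:lacunary},
  \begin{equation*}
    \Bigl\|\Bigl(\sum_{j\equiv\nu}|T_{j}\psi_{j}^{2}f|^{2}\Bigr)^{1/2}\Bigr\|_{p}
    \le\mathbb{E}\|\mathcal{G}_{\nu}f_{\nu}^{\epsilon}\|_{p}
    \le C\,\mathbb{E}\|f_{\nu}^{\epsilon}\|_{p}
    \le C\|\mathcal{S}_{\nu}f\|_{p}.
  \end{equation*}
  Finally we use both inequalities in \eqref{eq:LP}, the subadditivity of $x\mapsto x^{p/2}$, and H\"older's inequality in $\nu$:
  \begin{equation*}
  \begin{split}
    \Bigl\|\sum_{j}\psi_{j}T_{j}\psi_{j}^{2}f\Bigr\|_{p}^{p}
    &\le C\int\Bigl(\sum_{j}|T_{j}\psi_{j}^{2}f|^{2}\Bigr)^{p/2}
    \le C\int\sum_{\nu}(\mathcal{S}_{\nu}f)^{p}\\
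    &\le Cm^{1-\frac p2}\int\Bigl(\sum_{\nu}(\mathcal{S}_{\nu}f)^{2}\Bigr)^{p/2}
    \le Cm^{1-\frac p2}\|f\|_{p}^{p}.
  \end{split}
  \end{equation*}
  Since $m\le C\log\Lambda$, this is \eqref{eq:sum}.
\end{proof}

\subsection{Locality of H\"older continuous multipliers}
The hypothesis $(\mathrm{S}_{q})$ contains no information about the decay of kernels. Nevertheless it implies locality.

\begin{lemma}\label{lem:local}
  Assume $(\mathrm{S}_{q})$ for some $1\le q<2$, and let $0<\delta<1$. There are $c=c(q,\delta,N)>0$ and $C=C(q,\delta,K,M,N)$ with the following property. If $F\in C^{\delta}(\mathbb{R})$ is supported in $[1/2,2]$, then $F(tH)$ is $(C\|F\|_{C^{\delta}},c)$-local at scale $t$, for every $t>0$.
\end{lemma}

\begin{proof}
  We first show that
  \begin{equation}\label{eq:group}
    \|e^{iyQ_{t}}\|_{q'\to q'}=\|e^{-iyQ_{t}}\|_{q\to q}\le C(1+|y|)^{N},\qquad y\in\mathbb{R}.
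  \end{equation}
  Write $x=(1+\lambda)^{-1}$ and $k(\lambda)=e^{iyx}-1-(e^{iy}-1)x$. As a function of $x$, $k$ vanishes at $0$ and at $1$. Moreover $\lambda\partial_{\lambda}=-x(1-x)\partial_{x}$ and $x(1-x)=\psi(\lambda)$. Therefore
  \begin{equation*}
    |(\lambda\partial_{\lambda})^{l}k(\lambda)|\le C(1+|y|)^{N}\psi(\lambda),\qquad0\le l\le N,
  \end{equation*}
  and so $\|\phi S_{2^{j}}k\|_{C^{N}}\le C2^{-|j|}(1+|y|)^{N}$. Since
  \begin{equation*}
    e^{iyQ_{t}}=1+(e^{iy}-1)Q_{t}+\sum_{j\in\mathbb{Z}}(\phi S_{2^{j}}k)(2^{-j}tH),
  \end{equation*}
  estimate \eqref{eq:group} follows from $(\mathrm{S}_{q})$.

  Let $u,f,b,\theta$ be as in \eqref{eq:test}, and let $\kappa=\frac1q-\frac12$, so that $\kappa+\frac1{q'}=\frac12$. We have
  \begin{equation*}
    [u,e^{iyQ_{t}}]=i\int_{0}^{y}e^{i(y-s)Q_{t}}[u,Q_{t}]e^{isQ_{t}}\,ds.
  \end{equation*}
  The first factor in the integral is unitary on $L^{2}$. We estimate the second by \eqref{eq:comm} and the third by \eqref{eq:group}. In view of \eqref{eq:tocomm}, this gives
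  \begin{equation}\label{eq:wave}
    \|\one{\{u=0\}}e^{iyQ_{t}}f\|_{2}\le
    C(1+|y|)^{N+1}(\theta b)^{\kappa}\|f\|_{q'}\le
    C(1+|y|)^{N+1}\theta^{\kappa}b^{1/2}.
  \end{equation}

  Now $F(tH)=h(Q_{t})$, where $h(x)=F((1-x)/x)$ is supported in $[1/3,2/3]$ and $\|h\|_{C^{\delta}}\le C\|F\|_{C^{\delta}}$. Fix $\chi\in C^{\infty}_{c}(-1,1)$ with $\chi(0)=1$. For $Y\ge1$ let
  \begin{equation*}
    h_{Y}(x)=\frac1{2\pi}\int\chi(y/Y)\widehat h(y)e^{iyx}\,dy.
  \end{equation*}
  Then $\|h-h_{Y}\|_{L^{\infty}}\le CY^{-\delta}\|h\|_{C^{\delta}}$ and $|\widehat h|\le\|h\|_{L^{\infty}}$. We apply the spectral theorem to $h-h_{Y}$ and \eqref{eq:wave} to $h_{Y}$, and obtain
  \begin{equation*}
    \|\one{\{u=0\}}F(tH)f\|_{2}\le
    C\|F\|_{C^{\delta}}\bigl(Y^{-\delta}+Y^{N+2}\theta^{\kappa}\bigr)b^{1/2}.
  \end{equation*}
  The choice $Y=\theta^{-\kappa/(N+2+\delta)}$ gives \eqref{eq:local} with $c=\kappa\delta/(N+2+\delta)$.
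\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{the:log}]
  Let $\psi_{j}=\psi(2^{j}H)$ and $T_{j}=(\phi\psi^{-3})(2^{j}H)\,g(H)$. Then $\|T_{j}\|_{2\to2}\le CA$. The function $\widetilde\phi=S_{1/2}\phi+\phi+S_{2}\phi$ equals $1$ on $[1/2,2]$, hence
  \begin{equation*}
    T_{j}=(\widetilde\phi\,\psi^{-3})(2^{j}H)\cdot\phi(2^{j}H)g(H).
  \end{equation*}
  The function $\widetilde\phi\,\psi^{-3}$ is a sum of three dilates of smooth functions supported in $[1/2,2]$. By $(\mathrm{S}_{q})$ we get $\|T_{j}\|_{q\to q}\le CA$.

  Next, $T_{j}\psi_{j}=F_{j}(2^{j}H)$ with $F_{j}=\psi^{-2}\phi S_{2^{-j}}g$, and $\|F_{j}\|_{C^{\delta}}\le CB$. By Lemma \ref{lem:local}, $T_{j}\psi_{j}$ is $(CB,c)$-local at scale $2^{j}$. Thus Proposition \ref{pro:sum} applies to the operators $T_{j}/(CA)$, with $\Lambda=2+CB/A$. As $J\to\infty$,
  \begin{equation*}
    \sum_{|j|\le J}\psi_{j}T_{j}\psi_{j}^{2}=\sum_{|j|\le J}\phi(2^{j}H)g(H)\longrightarrow g(H)
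  \end{equation*}
  strongly in $L^{2}$, and \eqref{eq:log} follows by Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:main}]
  Since $\B$ is admissible, \eqref{eq:single} implies $(\mathrm{S}_{q})$. We have $\phi(tH)g(H)=(\phi S_{1/t}g)(tH)$ and $\B\subseteq C^{\delta}$. The hypotheses of Theorem \ref{the:log} therefore hold with $A=B=C\sup_{t}\|\phi S_{t}g\|_{\B}$. This proves \eqref{eq:multi} for $q<p\le2$. The case $2<p<q'$ follows from $g(H)^{*}=\overline g(H)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:order}]
  (i) Let $g$ be supported in $[1/2,2]$, and let $G(\lambda)=e^{\lambda}g(\lambda)$. Then
  \begin{equation*}
    g(tH)=\frac1{2\pi}\int\widehat G(\xi)e^{-(1-i\xi)tH}\,d\xi.
  \end{equation*}
  Hence $\|g(tH)\|_{q\to q}\le CM\|\bra{\xi}^{a}\widehat G\|_{L^{1}}\le CM\|\bra{\xi}^{a}\widehat g\|_{L^{1}}$, where the last inequality holds because $G$ is the product of $g$ with a fixed test function. Now apply Theorem \ref{the:main}. The bound for $H^{iy}$ follows from $\mu_{a}(\lambda^{iy})\le C(1+|y|)^{a}$.

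  (ii) By duality we may assume $p\le2$. Consider the bilinear maps $(g,f)\mapsto(\widetilde\phi g)(tH)f$. Uniformly in $t$, they are bounded from $H^{s}_{r}(\mathbb{R})\times L^{p}$ to $L^{p}$ and from $H^{N+1}_{r}(\mathbb{R})\times L^{q}$ to $L^{q}$. By complex interpolation, given $\sigma>s$, estimate \eqref{eq:single} holds with the norm of $H^{\sigma}_{r}$ on $L^{q_{1}}$, for some $q_{1}<p$ close to $p$. Apply Theorem \ref{the:main} with the exponent $q_{1}$.
\end{proof}

\section{Holomorphic functions: proof of Theorem \ref{the:angle}}\label{sec:holo}

We now write $Q_{w}=(1+wH)^{-1}$ also for complex $w$ with $|\arg w|<\pi$. By (D) and a Neumann series, $\omega_{p}<\pi$. By duality we may assume $1<p<2$. Fix
\begin{equation*}
  \omega_{p}<\nu_{0}<\nu_{1}<\nu<\pi.
\end{equation*}
We must prove \eqref{eq:hinfty}.

We begin by lowering the exponent. The operators $Q_{w}$ are uniformly bounded on $L^{p}$ for $|\arg w|\le\pi-\nu_{0}$, and on $L^{1}$ for $w>0$. For $t>0$ and $|\vartheta|\le\pi-\nu_{0}$, apply Stein's interpolation theorem to the family
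\begin{equation*}
  \zeta\mapsto(1+te^{i\vartheta(1-\zeta)}H)^{-1},\qquad0\le\Re\zeta\le1,
\end{equation*}
which is bounded and analytic with values in the operators on $L^{2}$. We find that $Q_{w}$ is uniformly bounded on $L^{q}$, where $\frac1q=\frac{1-\eta}{p}+\eta$, for $|\arg w|\le(1-\eta)(\pi-\nu_{0})$. Taking $\eta>0$ small, and recalling that $Q_{w}^{*}=Q_{\overline w}$, we obtain an exponent $1<q<p$ such that
\begin{equation}\label{eq:sector}
  \|Q_{w}\|_{q\to q}+\|Q_{w}\|_{2\to2}+\|Q_{w}\|_{q'\to q'}\le C,
  \qquad|\arg w|\le\pi-\nu_{1}.
\end{equation}

Next we extend \eqref{eq:comm} to complex $w$. Let $|\arg w|=\pi-\nu_{1}$ and $s=|w|$. The operator
\begin{equation*}
  D=(1+sH)Q_{w}=\frac sw+\Bigl(1-\frac sw\Bigr)Q_{w}
  \qquad\text{has inverse}\qquad
  D^{-1}=\frac ws+\Bigl(1-\frac ws\Bigr)Q_{s}.
\end{equation*}
From $[u,D]=-D[u,D^{-1}]D$ we get
\begin{equation*}
  [u,Q_{w}]=\frac ws\,D\,[u,Q_{s}]\,D.
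\end{equation*}
By \eqref{eq:sector}, $D$ is uniformly bounded on $L^{2}$ and on $L^{q'}$. Hence, for $u$ as in Lemma \ref{lem:comm} and $\kappa=\frac1q-\frac12$,
\begin{equation}\label{eq:commw}
  \|[u,Q_{w}]f\|_{2}\le C\,(|w|\,\E(u))^{\kappa}\|f\|_{q'}.
\end{equation}

Let $g$ be holomorphic on $\Sigma_{\nu}$ with $|g|\le1$. For $k=1,2$ and $t>0$, Cauchy's formula gives
\begin{equation}\label{eq:cauchy}
  \psi(tH)^{k}g(H)=\frac1{2\pi i}\int_{\partial\Sigma_{\nu_{1}}}
  \psi(tz)^{k}g(z)\,Q_{-1/z}\,\frac{dz}z,
\end{equation}
and on the contour $|\psi(tz)|\le C\min\{t|z|,(t|z|)^{-1}\}$. Taking $k=1$ and using \eqref{eq:sector}, we see that $T^{(t)}=\psi(tH)g(H)$ is bounded on $L^{2}$ and on $L^{q}$, uniformly in $t$. Taking $k=2$ and using \eqref{eq:commw}, we obtain
\begin{equation*}
  \|[u,T^{(t)}\psi(tH)]f\|_{2}\le
  C\,\E(u)^{\kappa}\|f\|_{q'}\int_{\partial\Sigma_{\nu_{1}}}|\psi(tz)|^{2}|z|^{-\kappa}\frac{|dz|}{|z|}
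  \le C\,(t\,\E(u))^{\kappa}\|f\|_{q'}.
\end{equation*}
Under the conditions \eqref{eq:test} the right hand side is at most $C\theta^{\kappa}b^{1/2}$. By \eqref{eq:tocomm}, $T^{(t)}\psi(tH)$ is $(C,\kappa)$-local at scale $t$.

We can therefore apply Proposition \ref{pro:sum} to a fixed multiple of the operators $T_{j}=T^{(2^{j}\tau)}$. It gives
\begin{equation*}
  \Bigl\|\sum_{|j|\le J}\psi(2^{j}\tau H)^{4}g(H)\Bigr\|_{p\to p}\le C
\end{equation*}
uniformly in $J$, $\tau$ and $g$. Integrate this over $1\le\tau\le2$ with respect to $d\tau/\tau$, and let $J\to\infty$. The integrals converge strongly in $L^{2}$ to $c_{0}\,g(H)$, where $c_{0}=\int_{0}^{\infty}\psi(\lambda)^{4}d\lambda/\lambda>0$. By Fatou's lemma, $\|g(H)\|_{p\to p}\le C/c_{0}$. This proves \eqref{eq:hinfty} for every $\nu>\omega_{p}$, and with it the theorem. \qed

\begin{remark}\label{rem:maximal}
  It follows that Stein's maximal theorem holds in the whole sector of bounded analyticity: if $0\le\vartheta_{0}<\frac\pi2-\omega_{p}$, then
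  \begin{equation*}
    \Bigl\|\sup_{|\arg z|\le\vartheta_{0}}|e^{-zH}f|\Bigr\|_{p}\le C\|f\|_{p}.
  \end{equation*}
  We use the Mellin transform argument of \cite{Cow}. For $|\vartheta|\le\vartheta_{0}$ one has
  \begin{equation*}
    e^{-e^{i\vartheta}\lambda}-\frac1{1+\lambda}=
    \frac1{2\pi}\int\Gamma(-iy)\bigl(e^{-\vartheta y}-\Gamma(1+iy)\bigr)\lambda^{iy}\,dy,
  \end{equation*}
  and the coefficient of $\lambda^{iy}$ is $O(e^{-(\pi/2-\vartheta_{0})|y|})$. Theorem \ref{the:angle} gives $\|H^{iy}\|_{p\to p}\le C_{\nu}e^{\nu|y|}$ for every $\nu>\omega_{p}$. The remaining term $\sup_{t}|Q_{t}f|$ is controlled by (D) and \eqref{eq:hopf}.
\end{remark}

\section{The electromagnetic Laplacian and weighted spaces}\label{sec:em}

Let $\Omega\subseteq\mathbb{R}^{n}$ be an open set, and consider
\begin{equation}\label{eq:em}
  H=(i\nabla-A(x))^{2}+V(x),\qquad
  A\in L^{2}_{loc}(\Omega,\mathbb{R}^{n}),\quad0\le V\in L^{1}_{loc}(\Omega).
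\end{equation}
The operator is defined by the quadratic form $\|(i\nabla-A)f\|_{2}^{2}+\|V^{1/2}f\|_{2}^{2}$. The form domain is the maximal one for Neumann conditions, and the closure of $C^{\infty}_{c}(\Omega)$ for Dirichlet conditions.

\begin{proposition}\label{pro:em}
  For every open set $\Omega$, and for both boundary conditions, the operator \eqref{eq:em} satisfies (D) with $K=1$.
\end{proposition}

\begin{proof}
  Let $L$ be the Laplacian on $\Omega$ with the same boundary conditions. It is a Markov generator \cite{Ouh}. The diamagnetic inequality $|e^{-tH}f|\le e^{-tL}|f|$ holds in this generality by \cite{HuS}.
\end{proof}

With Neumann conditions on a rough set, the semigroup need not map $L^{2}$ into any $L^{p}$ with $p>2$, and the spectrum of the Laplacian can depend on $p$ \cite{Kun}. No theory based on heat kernel bounds applies to such operators. Theorem \ref{the:angle} identifies the angle of their $H^{\infty}$ calculus, and Theorem \ref{the:main} reduces their multiplier theory to one scale.

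Potentials with a large negative part lead to weighted estimates, by the usual ground state transform.

\begin{proposition}\label{pro:weights}
  Let $H,H_{0}\ge0$ be selfadjoint on $L^{2}(X)$. Suppose that $e^{-tH_{0}}$ preserves positivity and that $|e^{-tH}f|\le Ke^{-tH_{0}}|f|$. Let $h$ be a measurable function with $0<h<\infty$ and $e^{-tH_{0}}h\le h$ for all $t>0$. Then Theorems \ref{the:main}, \ref{the:log} and \ref{the:angle} and Corollary \ref{cor:order} hold for $H$, provided that each space $L^{r}$ in their hypotheses and conclusions is replaced by $L^{r}(h^{2-r}dx)$.
\end{proposition}

\begin{proof}
  The map $Uf=f/h$ is an isometry of $L^{r}(h^{2-r}dx)$ onto $L^{r}(h^{2}dx)$ for every $r$, and it is unitary for $r=2$. If $0\le f\le1$, then $0\le h^{-1}e^{-tH_{0}}(hf)\le1$. Thus $UH_{0}U^{-1}$ is a Markov generator on $(X,h^{2}dx)$, and $UHU^{-1}$ satisfies (D).
\end{proof}

In particular, if $h$ and $1/h$ are bounded, the results hold on the unweighted spaces.

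\begin{remark}\label{rem:products}
  Domination of semigroups and the estimate \eqref{eq:growth} are both preserved by products. Suppose that, for $i=1,2$, the operator $H_{i}$ acts on $X_{i}$, satisfies $|e^{-tH_{i}}f|\le K_{i}e^{-tL_{i}}|f|$ with $L_{i}$ a Markov generator, and satisfies \eqref{eq:growth} on $L^{1}$ with exponent $a_{i}>0$. Then $H=H_{1}+H_{2}$ on $X_{1}\times X_{2}$ obeys
  \begin{equation*}
    \|g(H)\|_{p\to p}\le C\mu_{a_{1}+a_{2}}(g),\qquad1<p<\infty,
  \end{equation*}
  by Corollary \ref{cor:order}. No Calder\'on--Zygmund theory is needed on either factor.
\end{remark}

\appendix
\section{Two examples}\label{sec:appendix}

We verify the assertions of Remark \ref{rem:sharp} by adapting classical examples. Let $1<p<2$. Below, $\eta\ne0$ is a Schwartz function on $\mathbb{R}$ whose Fourier transform is supported in a sufficiently small neighbourhood of the origin.

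\subsection{The logarithm in \eqref{eq:log}}
Let $H=-d^{2}/dx^{2}$, which satisfies (D) and $(\mathrm{S}_{1})$. Take $\chi\in C^{\infty}_{c}(0.9,1.1)$ equal to $1$ near $1$, fix a large constant $R$, and define $g$ by
\begin{equation*}
  g(\xi^{2})=\sum_{j=1}^{J}\chi(2^{-j}|\xi|)e^{ijR|\xi|}.
\end{equation*}
Each dyadic piece of $g$ is a sum of boundedly many modulated bumps. Hence we may take $A\le C$ for any $q$, and $\log(2+B)\le CJ$. For $f=\eta(x)\sum_{j=1}^{J}e^{i2^{j}x}$ we have $\|f\|_{p}\le CJ^{1/2}$, whereas
\begin{equation*}
  g(H)f(x)=\sum_{j=1}^{J}\eta(x+jR)e^{i2^{j}(x+jR)},\qquad
  \|g(H)f\|_{p}\ge cJ^{1/p}.
\end{equation*}
Thus the exponent $\frac1p-\frac12$ cannot be lowered.

\subsection{The role of (D)}
Let $H$ be the Fourier multiplier on $\mathbb{R}$ with symbol $\cosh\xi$. If $g$ is supported in $[1/2,2]$, then $g(t\cosh\xi)$ is supported in at most two intervals of bounded length, and its $C^{2}$ norm is at most $C\|g\|_{C^{2}}$. Hence $(\mathrm{S}_{1})$ holds.

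Take $\chi\in C^{\infty}_{c}(-1/2,1/2)$ equal to $1$ near $0$. Define $g=0$ on $(0,1]$ and
\begin{equation*}
  g(\cosh\xi)=\sum_{j=1}^{J}\epsilon_{j}\chi(|\xi|-j),\qquad\epsilon_{j}=\pm1.
\end{equation*}
For every $N$, $\sup_{t}\|\phi S_{t}g\|_{C^{N}}$ is bounded independently of $J$ and of the signs. For $f=\eta(x)\sum_{j=1}^{J}e^{ijx}$ we have $\|f\|_{p}\le CJ^{1-1/p}$. By Khintchine's inequality, $\|g(H)f\|_{p}\ge cJ^{1/2}$ for a suitable choice of signs. Since $1-\frac1p<\frac12$, estimate \eqref{eq:multi} fails on $L^{p}$, and by duality on $L^{p'}$, for every admissible norm.

\end{document}
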